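\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thmK}{Krasinkiewicz's Theorem}
\numberwithin{equation}{section}
\newcommand{\omC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pa}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Pseudo-circles and pseudo-arcs as Julia components]{Pseudo-circles and pseudo-arcs as\\ wandering Julia components of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
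We show that pseudo-circles occur as wandering Julia components of rational maps in every degree at least four, and pseudo-arcs in every degree at least five. Lakes of Wada continua occur as well. If no critical point lies in a wandering Julia component, then either all separating wandering Julia components are Jordan curves, or uncountably many of them are pseudo-circles.
\end{abstract}
\maketitle

\section{Introduction}
A rational map $f$ of degree at least two divides the sphere $\omC$ into the Fatou set $F_f$, where the iterates are locally normal, and the Julia set $J_f$; see \cite{Mi1}. The components of these sets are called Fatou domains and Julia components. A component is {\bf wandering} if its forward images are pairwise distinct. By Sullivan's theorem, no Fatou domain wanders \cite{Su}. In contrast, a disconnected Julia set has uncountably many wandering components. McMullen reduced the non-trivial periodic Julia components to connected Julia sets \cite{Mc}. What remains is to determine which continua occur as wandering Julia components.

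For polynomials only points occur. This is due to Branner and Hubbard in degree three \cite{BH}, and to Qiu and Yin \cite{QY} and Kozlovski and van Strien \cite{KS} in general. For rational maps, Jordan curves also occur \cite{Mc}, already in degree three \cite{Go}. Pilgrim and Tan showed that nothing else occurs for geometrically finite maps \cite{PT}.

Later work has recovered parts of this picture for wider classes of maps. Cui, Peng and Tan \cite{CPT1} gave a condition on the critical values under which the iterates of a wandering Julia component eventually have one or two complementary components. Cui, Peng and Yang \cite{CPY} obtained the same conclusion for all cubic maps. Recently Zeng \cite{Ze}, after Gao, Xu and Yang \cite{GXY}, proved that a wandering Julia component which meets the boundary of a Fatou domain is a point. These results leave two questions. Is a wandering Julia component with connected complement a point? Is a wandering Julia component a Jordan curve if all its iterates have two complementary components?

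We show that both answers are negative in a strong sense, even when the wandering Julia components contain no critical points. A continuum is {\bf hereditarily indecomposable} if any two of its subcontinua are either disjoint or nested. In particular it contains no arc. A continuum is {\bf arc-like} (resp.\ {\bf circle-like}) if it admits maps onto an arc (resp.\ a circle) with arbitrarily small fibers. A {\bf pseudo-arc} is a hereditarily indecomposable arc-like continuum. A {\bf pseudo-circle} is a hereditarily indecomposable circle-like continuum in $\omC$ which separates $\omC$. Each is unique up to homeomorphism \cite{Bi,Fe}.

\begin{thm}\label{thm:main}
For every $d\ge4$ there is a rational map $f$ of degree $d$, with no critical point in a wandering Julia component, such that
\begin{itemize}
\item[(1)] for uncountably many wandering Julia components $X$, all the sets $f^n(X)$, $n\ge0$, are pseudo-circles;
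\item[(2)] if $d\ge5$, then for uncountably many wandering Julia components $X$, all the sets $f^n(X)$, $n\ge0$, are pseudo-arcs.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:wada}
For every $n\ge3$, some rational map of degree $n+3$ has a wandering Julia component which has exactly $n$ complementary components and is the boundary of each of them.
\end{thm}

The pseudo-circle is not a peculiarity of our construction. By the next theorem it is forced as soon as a single separating component fails to be a Jordan curve.

\begin{thm}\label{thm:dich}
Let $f$ be a rational map with no critical point in a wandering Julia component. Then either every wandering Julia component which separates $\omC$ is a Jordan curve, or uncountably many wandering Julia components are pseudo-circles.
\end{thm}

A disconnected Julia set of a quadratic rational map is totally disconnected \cite{Mi2}. So Theorem \ref{thm:main} leaves open only degree three for pseudo-circles, and degrees three and four for pseudo-arcs. To our knowledge, no indecomposable Julia component of a rational map was known. For transcendental entire functions, pseudo-arcs were found by Rempe \cite{Re}, and Lakes of Wada by Mart\'i-Pete, Rempe and Waterman \cite{MRW}. We do not decide whether a whole rational Julia set can be indecomposable \cite{CMMR}, and the complementary components in Theorem \ref{thm:wada} are not Fatou domains.

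The proof uses annular systems, as in \cite{PT,CPT2}. An abstract annular system with a non-locally connected wandering component was found by Buff, as reported in \cite{CPT2}. In \S2 we show that unbounded winding of the nested annuli is by itself enough to produce hereditarily indecomposable components. The mechanism is Bing's crookedness \cite{Bi}, obtained by composing simpler maps as in \cite{MT}. Theorem \ref{thm:dich} follows in \S3. In \S4 we construct a quadratic polynomial whose external rays wind unboundedly around a pair of points. We follow the scheme of satellite bifurcations of Douady, Hubbard and S\o rensen \cite{So}, and add a computation of the winding gained at each step. In \S5 we insert this polynomial into a rational map and place two critical values at the pair of points. The surgery is modeled on Godillon's family \cite{Go}. Such polynomials were combined with an extra critical orbit, for a different purpose, by Henriksen \cite{He}.

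\section{Components of annular systems}
By an annulus we mean a hyperbolic doubly connected domain in $\omC$. An {\bf annular system} for a rational map $F$ consists of finitely many disjoint annuli, called vertices, and finitely many disjoint annuli $A_e$, indexed by letters $e$, such that
\begin{itemize}
\item each $A_e$ lies in a vertex (the source of $e$), and $F$ maps $A_e$ as an unbranched covering onto a vertex (the target of $e$);
\item a Julia component which meets a vertex is contained in it.
\end{itemize}

For each vertex $A$, fix a universal covering $\rho:\wt A\to A$ with deck group $\Z$, where $\wt A$ is a horizontal strip or half-plane containing $\R$. For each letter $e$ from $A$ to $A'$, fix a holomorphic map $h_e:\wt{A'}\to\wt A$ such that $\rho\circ h_e$ has image $A_e$ and $F\circ\rho\circ h_e=\rho$. In a word $w=e_1\cdots e_n$, the target of each letter is required to be the source of the next. Put $h_w=h_{e_1}\circ\cdots\circ h_{e_n}$ and $\rho_w=\rho\circ h_w$. Then $F^n\circ\rho_w=\rho$, and the image $A_w$ of $\rho_w$ is a component of the $n$-th preimage of a vertex. The map $\rho_w$ is a universal covering of $A_w$, with deck group $d_w\Z$ for some integer $d_w\ge1$, and
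$$h_w(z+d_w)=h_w(z)+\sigma_w,\qquad \sigma_w\in\{0,1,-1\}.$$
Call $w$ {\bf essential} if $\sigma_w\ne0$, which happens exactly when all its letters are essential. On essential words, $d_w$ and $\sigma_w$ are multiplicative and $h_w$ is injective. For such a word set
$$G_w(x)=\re h_w(\sigma_wd_wx),\qquad x\in\R .$$
The function $G_w(x)-x$ has period $1$. Its oscillation is the {\bf amplitude} $\amp(w)$.

Now fix a vertex $A$ and an essential word $b$ such that $A_b$ is compactly contained in $A$. Fix a closed horizontal strip $\Sigma\subset\wt A$ of finite height which contains $\R$ and the image of $h_b$. A {\bf block} is a word $u$ from $A$ to $A$ with $h_u(\wt A)\subset\Sigma$. Let $\mc L$ be the set of essential words from $A$ to $A$ which begin with $b$. These are blocks. To a sequence of blocks $u_1,u_2,\dots$ we associate
$$w_n=u_1\cdots u_n,\qquad T_n=\rho_{w_n}(\Sigma),\qquad X=\bigcap_{n\ge1}T_n=\bigcap_{n\ge1}A_{w_n}.$$
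Each $T_n$ is a closed annulus and $T_{n+1}\subset A_{w_{n+1}}\subset T_n$. So $X$ is a continuum.

\begin{thm}\label{thm:system}
The following hold in this setting.
\begin{itemize}
\item[(1)] If $\amp$ is bounded on $\mc L$, then $X$ is a Jordan curve whenever all $u_n\in\mc L$.
\item[(2)] If $\amp$ is unbounded on $\mc L$, and $\mc L$ contains two distinct words of equal length, then uncountably many of the sets $X$ with all $u_n\in\mc L$ are wandering Julia components and pseudo-circles.
\item[(3)] If in addition to the hypotheses of {\rm(2)} there are inessential blocks $u$ for which the interval $\re h_u(\R)$ is arbitrarily long, then uncountably many wandering Julia components are pseudo-arcs.
\end{itemize}
\end{thm}

In this section, distances are hyperbolic distances in the vertices and their coverings. Constants depend only on the data fixed before the sequence of blocks. By the Schwarz lemma there is $\tau<1$ such that $h_u$ is $\tau$-Lipschitz for every block $u$. On $\Sigma$, a bound on the hyperbolic distance gives a bound on the Euclidean distance, and conversely. Hence, uniformly over all words $v$ which are blocks or begin with $b$,
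\begin{equation}\label{eq:coarse}
\dist(z,z')=O(1)\ \Longrightarrow\ |h_v(z)-h_v(z')|=O(1).
\end{equation}
Define $p_n:T_n\to\R/d_{w_n}\Z$ by $p_n(\rho_{w_n}(z))=\re z$. Its fibers are arcs of length $O(\tau^n)$ joining the two boundary curves of $T_n$.

\begin{lem}\label{lem:thin}
The set $X$ is a Julia component. It is wandering if the sequence of letters of $u_1u_2\cdots$ is not eventually periodic. Moreover,
\begin{itemize}
\item[(1)] if all $u_n$ are essential, then $X$ is circle-like, and $\omC\sm X$ has exactly two components, each with boundary $X$;
\item[(2)] if infinitely many $u_n$ are inessential, then $X$ is a point or is arc-like.
\end{itemize}
\end{lem}

\begin{proof}
Let $x\in X$ and let $|w_n|$ be the length of $w_n$. The point $F^{|w_n|}(x)$ lies in the compact set $\rho(\Sigma)\subset A$, and the hyperbolic derivative of $F^{|w_n|}$ at $x$ is at least $\tau^{-n}$. Thus $X\subset J_F$. The Julia component containing $X$ is mapped into $A$ by $F^{|w_n|}$. So it lies in every $A_{w_n}$ and equals $X$. The letters record the itinerary of $X$ among the disjoint sets $A_e$, which gives the second assertion.

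(1) The two complementary discs of $T_n$ increase with $n$, and their unions are the components of $\omC\sm X$. Every point of $X$ is within $O(\tau^n)$ of both discs. Every fiber of $p_n$ joins the two components, so $p_n|_X$ is onto.

(2) If $u_{n+1}$ is inessential, then $\rho$ is injective on $h_{u_{n+1}}(\Sigma)$. So is $\rho_{w_n}$, since $\rho=F^{|w_n|}\circ\rho_{w_n}$. Hence $p_n|_X$ lifts to a real-valued map, whose fibers have diameter $O(\tau^n)$.
\end{proof}

\begin{lem}\label{lem:steps}
Suppose that $\amp$ is unbounded on $\mc L$. There is a constant $C_0$ such that for every $u\in\mc L$, some $u'\in\mc L$ satisfies $1\le\amp(uu')-\amp(u)\le C_0$.
\end{lem}

\begin{proof}
For an essential letter $e$, the distance from $h_e(\sigma_ed_ex)$ to $x$ is a periodic function of $x\in\R$, hence bounded. By \eqref{eq:coarse}, appending an essential letter to an essential word which begins with $b$ changes its amplitude by $O(1)$.

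Let $v\in\mc L$ and $y=\sigma_ud_ux$. Again by \eqref{eq:coarse},
$$G_{uv}(x)=\re h_u(G_v(y))+O(1)=G_u\Big(x+\sigma_u\frac{G_v(y)-y}{d_u}\Big)+O(1).$$
Thus $\amp(uv)\ge\amp(v)/d_u-\amp(u)-O(1)$, and we may fix $v$ with $\amp(uv)\ge\amp(u)+1$. Consider the prefixes of $v$, from $b$ to $v$ itself. Complete each of them to a word $u'\in\mc L$ by as few letters as possible. Fewer letters are needed than there are vertices. The first of the resulting numbers $\amp(uu')$ is $\amp(u)+O(1)$, consecutive ones differ by $O(1)$, and the last is $\amp(uv)$. Take the first which is at least $\amp(u)+1$.
\end{proof}

\begin{lem}\label{lem:crooked}
Suppose that $\amp$ is unbounded on $\mc L$. There is a constant $C_*$ such that for every $N>0$, some $u\in\mc L$ has the following property. If $Y,Z\subset h_u(\Sigma)$ are intersecting continua, $y\in Y$, $z\in Z$ and $|\re y-\re z|\le N$, then
$$\min\{\dist(y,Z),\dist(z,Y)\}\le C_*.$$
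\end{lem}

We call such a block {\bf $N$-crooked}. The point is that $C_*$ does not depend on $N$.

\begin{proof}
By Lemma \ref{lem:steps}, fix words $v_1,v_2,\dots\in\mc L$ such that $v_{k+1}$ is $v_k$ followed by a block and $1\le\amp(v_{k+1})-\amp(v_k)\le C_0$. The sets $h_{v_k}(\Sigma)$ decrease. By \eqref{eq:coarse}, there is $C_1$ with $|h_{v_k}(\zeta)-h_{v_k}(\re\zeta)|\le C_1$ for all $k$ and all $\zeta\in\Sigma$. Take $u=v_M$ with $\amp(v_M)\ge N$.

We may assume that $\ell=\re z-\re y\ge0$. If $\ell<\amp(v_1)+2+2C_1$, then $\dist(y,z)=O(1)$. Otherwise let $k$ be the largest index with $\amp(v_k)+2+2C_1\le\ell$. Then $k<M$. Write $v=v_k$, $G=G_v$ and $a=\amp(v)$. Define $p:h_v(\Sigma)\to\R$ by $p(h_v(\zeta))=\sigma_v\re\zeta/d_v$. This map is continuous and
\begin{equation}\label{eq:proj}
|\re\xi-G(p(\xi))|\le C_1\qquad\text{for }\xi\in h_v(\Sigma).
\end{equation}
Put $s=p(y)$, $t=p(z)$ and $C_2=2+4C_1+C_0$. Then $a+2\le G(t)-G(s)\le a+C_2$.

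Let $[m,m+a]$ be the range of $G(x)-x$, and let $x_0=G(s)-m$. Then $s\le x_0$ and $t\ge G(t)-m-a\ge x_0+2$. By periodicity, there are $t'\in[x_0,x_0+1]$ and $s'\in[x_0+1,x_0+2]$ with $G(t')=t'+m+a$ and $G(s')=s'+m$. Hence
$$s\le t'\le s'\le t,\qquad |G(t')-G(t)|\le C_2,\qquad |G(s')-G(s)|\le2.$$
The sets $p(Y)\ni s$ and $p(Z)\ni t$ are intersecting intervals. So $t'\in p(Y)$ or $s'\in p(Z)$. By \eqref{eq:proj}, $\dist(z,Y)=O(1)$ in the first case and $\dist(y,Z)=O(1)$ in the second.
\end{proof}

\begin{lem}\label{lem:HI}
If $u_{n+1}$ is $2d_{w_n}$-crooked for infinitely many $n$, then $X$ is hereditarily indecomposable.
\end{lem}

\begin{proof}
Suppose that $Y,Z\subset X$ are intersecting continua, $y\in Y\sm Z$ and $z\in Z\sm Y$. Take a large $n$ as in the statement. Since the fibers of $p_n$ are small, $p_n(z)\notin p_n(Y)$ and $p_n(y)\notin p_n(Z)$. So $Y$ and $Z$ lift under $\rho_{w_n}$ to continua in $\Sigma$, each of horizontal width less than $d_{w_n}$. Choose lifts which intersect. They lie in $h_{u_{n+1}}(\Sigma)$, because this set is invariant under integer translations. Apply Lemma \ref{lem:crooked} and then the $\tau^n$-Lipschitz map $\rho_{w_n}$. We obtain $\min\{\dist(y,Z),\dist(z,Y)\}\le C_*\tau^n$, which is false for large $n$.
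\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:system}]
(1) For each $u\in\mc L$ there is $m_u\in\R$ such that the distance from $h_u(\sigma_ud_ux)$ to $x+m_u$ is $O(1)$, uniformly in $u$ and $x\in\R$. So we can choose real numbers $c_n$ inductively such that the closed curves $\Gamma_n(x)=\rho_{w_n}(\sigma_{w_n}d_{w_n}(x+c_n))$, $x\in\R/\Z$, satisfy $\dist(\Gamma_{n+1}(x),\Gamma_n(x))=O(\tau^n)$. They converge uniformly. The limit has image $X$, since $\Gamma_n$ lies in $T_n$ and meets every fiber of $p_n$. Thus $X$ is locally connected. By Lemma \ref{lem:thin}(1) and Carath\'eodory's theorem, each point of $X$ is accessible from both complementary components. By Schoenflies' converse of the Jordan curve theorem, $X$ is a Jordan curve.

(2) Choose the blocks $u_{n+1}$ by alternating two rules: take either of the two given words of equal length; take a $2d_{w_n}$-crooked block. This gives uncountably many sequences of letters, and hence uncountably many disjoint sets $X$. Only countably many of the sequences are eventually periodic. Now apply Lemmas \ref{lem:thin} and \ref{lem:HI}.

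(3) Begin with $n_0$ blocks from $\mc L$. Then apply cyclically the two rules above and a third: take an inessential block $u_{n+1}$ such that $\re h_{u_{n+1}}(\R)$ is longer than $d_{w_n}$. By Lemmas \ref{lem:thin} and \ref{lem:HI}, it is enough to show that $X$ is not a point. Under each rule, $p_n(T_{n+1})$ is the whole circle. So every point of $T_n$ is within $O(\tau^n)$ of $T_{n+1}$, and every point of $T_{n_0}$ is within $O(\tau^{n_0})$ of $X$. But $T_{n_0}$ contains an essential loop of the compact annulus $\rho(\Sigma)$, so its diameter has a positive lower bound independent of $n_0$. It remains to take $n_0$ large.
\end{proof}

\section{Separating wandering Julia components}
This section contains the proof of Theorem \ref{thm:dich}. The decomposition below is in the spirit of \cite{PT}. Let $f$ be as in the theorem, and let $K$ be a wandering Julia component which separates $\omC$. Write $K_n=f^n(K)$.

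Let $\mc E$ consist of one periodic Fatou domain, the Fatou domains and Julia components which contain critical values, and all their forward images. By the hypothesis and Sullivan's theorem, $\mc E$ is finite. Its union $E$ is forward invariant and disjoint from all wandering Julia components. For a wandering Julia component $L$, let $\nu(L)$ be the number of components of $\omC\sm L$ which meet $E$, and let $L^*\supset L$ be the complement of their union.

Suppose that $\nu(L)\le2$ and that $L'$ is a Julia component with $f(L')=L$. The continuum $L^*$ has a disc or an annulus without critical values as a neighborhood. Therefore the component of $f^{-1}(L^*)$ containing $L'$ has $\nu(L)$ complementary components. It is disjoint from $E$, so
\begin{equation}\label{eq:nu}
\nu(L')\le\nu(L),\qquad\text{and}\quad f(L'^*)\subset L^*\ \text{ if }\nu(L)=1.
\end{equation}

\begin{lem}\label{lem:two}
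We have $\nu(K_n)=2$ for all large $n$.
\end{lem}

\begin{proof}
Two disjoint continua cannot both separate the same three points pairwise. So $\nu\ge3$ for only finitely many components. If $\nu(K_n)=1$ for infinitely many $n$, then by \eqref{eq:nu} this holds for all $n$, and $f^n(K^*)\subset K_n^*$. The set $K^*$ contains a component of $\omC\sm K$, on which the iterates omit $E$. This component is a Fatou domain with boundary in $K$. Hence it wanders, which is impossible.
\end{proof}

\begin{lem}\label{lem:model}
There is an annular system for $f$, with only essential letters, such that for all large $n$ the component $K_n$ lies in some $A_e$.
\end{lem}

\begin{proof}
For a partition $\pi$ of $\mc E$ into two parts $\mc E'$ and $\mc E''$, let $\mc W_\pi$ be the set of wandering Julia components $L$ with $\nu(L)=2$ which induce $\pi$. Let $U'(L)$ and $U''(L)$ be the components of $\omC\sm L$ containing the two parts. Then $\mc W_\pi$ is totally ordered by setting $L\prec M$ if $M\subset U''(L)$. For $L\prec M$, the set $A(L,M)=U''(L)\cap U'(M)$ is an annulus. It is disjoint from $E\cup L\cup M$ and has boundary in $L\cup M$. So it contains every Julia component which it meets.

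If $\#\mc W_\pi\ge2$, let $A_\pi$ be the union of these annuli. It is an annulus and contains all but at most two members of $\mc W_\pi$. A continuum in $A(L,M)$ which separates $E$ induces $\pi$. So two annuli $A(L,M)$ belonging to different partitions avoid each other's boundaries, and are therefore disjoint. We take the $A_\pi$ as vertices.

As the annuli $A_e$ we take the components of the sets $f^{-1}(A_\pi)$ which separate $E$. Such a component is disjoint from $E$ and induces a partition $\pi'$. It is an increasing union of essential subannuli $B$, each a component of some $f^{-1}(A(L,M))$. The two components of $\pa B$ lie in Julia components $L'$ and $M'$ over $L$ and $M$. By \eqref{eq:nu}, $L',M'\in\mc W_{\pi'}$, and $B$ lies in the annulus between them. Thus $A_e$ is an essential subannulus of $A_{\pi'}$.

By Lemma \ref{lem:two}, for large $n$ the component $K_{n+1}$ lies in a vertex and $K_n$ separates $E$. So $K_n$ lies in some $A_e$.
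\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
For large $N$, the component $K_N$ has an itinerary in the system of Lemma \ref{lem:model}. This itinerary is not eventually periodic. Otherwise some $K_n$ and $K_{n+p}$, $p\ge1$, have the same itinerary, and the annulus between them lies in $A_w$ for each of its prefixes $w$. The iterates then omit $E$ on this annulus. So it is a Fatou domain with boundary in $K_n\cup K_{n+p}$, and it wanders.

A sequence which is not eventually periodic has more than $k$ subwords of length $k$ \cite{MH}. Applying this to tails of the itinerary, we find three distinct words, of equal length and with the same source $A$, each of which occurs infinitely often. Their annuli are disjoint and essential in $A$. The middle one, say $A_b$, is compactly contained in $A$. Define $\mc L$ by this word $b$.

A tail of the itinerary is a concatenation of words of $\mc L$. They are not all powers of one word, so two of them satisfy $uu'\ne u'u$. Thus $\mc L$ contains two distinct words of equal length. If $\amp$ is unbounded on $\mc L$, Theorem \ref{thm:system}(2) gives uncountably many pseudo-circles. Otherwise some $K_n$ is a Jordan curve by Theorem \ref{thm:system}(1). Then so is $K$, because $f^n:K\to K_n$ is an unbranched covering.
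\end{proof}

\section{Winding of external rays}
Let $g_c(z)=z^2+c$, with $c$ in the Mandelbrot set $\mc M$. Let $K_c$ be the filled Julia set, and let $\psi_c:\C\sm\ol\D\to\C\sm K_c$ be the conformal map with $\psi_c(\zeta)\sim\zeta$ at $\infty$. For $v\in K_c\sm\{0\}$, the critical values $\pm v$ of $w+v^2/(4w)$ lie in $K_c$. So this map has an inverse branch
$$w_v(z)=\tfrac12\big(z+\sqrt{z^2-v^2}\big)$$
on $\C\sm K_c$ with $w_v(z)\sim z$ at $\infty$. Define a harmonic function on $\omC\sm\ol\D$ by
$$\Theta_{c,v}(\zeta)=\arg\frac{w_v(\psi_c(\zeta))}{\zeta},\qquad\Theta_{c,v}(\infty)=0 .$$
For fixed $\zeta$ it is continuous in $(c,v)$. The goal of this section is the following.

\begin{thm}\label{thm:spiral}
There exist $c\in\mc M$ and $v\in K_c\sm\{0\}$ such that $\Theta_{c,v}$ is unbounded.
\end{thm}

If the external ray of angle $t\in\R$ lands at a point other than $0$, let $W(c,t)$ be the limit of $\arg(\psi_c(\zeta)/\zeta)$ as $\zeta\to e^{2\pi it}$ radially. Here too the argument vanishes at $\infty$.

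\begin{lem}\label{lem:slide}
If the ray of angle $t$ lands at $v\ne0$, then $\Theta_{c,v}(re^{2\pi it})\to W(c,t)$ as $r\to1$.
\end{lem}

\begin{proof}
Put $\gamma(r)=\psi_c(re^{2\pi it})$ and $\gamma(1)=v$. Since $-\gamma$ is another ray, $\gamma(s)^2\ne\gamma(r)^2$ for $s<r$. So $\varrho(s,r)=\sqrt{1-\gamma(s)^2/\gamma(r)^2}$ has a continuous branch on $\{1\le s\le r\}$ which tends to $1$ as $r\to\infty$. It never equals $-1$. Hence $1+\varrho$ has a continuous argument which tends to $0$ as $r\to\infty$. On the diagonal $\varrho=0$, so this argument is a constant multiple of $2\pi$ there. For large $s$, the ratio $\gamma(s)/\gamma(r)$ is uniformly close to $s/r$, so $\re(1+\varrho)>0$ for all $r\ge s$. The constant is therefore $0$. Finally, $w_v(\gamma(r))=\gamma(r)(1+\varrho(1,r))/2$.
\end{proof}

We recall some standard facts \cite{DH,Mi1,Mi3}. Periodic rays land at periodic points. The rays landing at a parabolic point are periodic and form a non-empty finite set. Let $H$ be a hyperbolic component of $\mc M$ of period $P$. For $c\in H$, the Fatou domain $B_c$ containing $0$ is a Jordan domain on which $g_c^P$ has degree two. This map has one fixed point $\alpha(c)\in B_c$ and one fixed point $\beta(c)\in\pa B_c$. The multiplier $\lambda(c)$ of $\alpha(c)$ extends to a homeomorphism $\lambda:\ol H\to\ol\D$. The Julia set and the rays move together by a holomorphic motion over $H$.

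Call $(c_0,v_0)$ a {\bf satellite pair} of type $(p,q)$, $q\ge2$, if $v_0$ has exact period $p$ under $g_{c_0}$, its multiplier is a primitive $q$-th root of unity, and $g_{c_0}^{pn}(0)\to v_0$. Then $v_0\ne0$. Let $v(c)$ be the holomorphic continuation of $v_0$, and let $\mu(c)$ be its multiplier under $g_c^{pq}$. The function $\mu$ is non-constant and $\mu(c_0)=1$.

\begin{lem}\label{lem:local}
Let $(c_0,v_0)$ be a satellite pair of type $(p,q)$, let the ray of angle $t$ land at $v_0$, and let $\delta>0$. Suppose that $c$ is close enough to $c_0$ and $\mu(c)\in\R\sm\{1\}$. Then $c$ lies in a hyperbolic component and $|W(c,t)-W(c_0,t)|<\delta$. The ray of angle $t$ for $g_c$ lands at a point $x\in\pa B_c$, which is joined to $\alpha(c)$ by a path in $(B_c\cup\{x\})\cap D(v_0,\delta)$. Moreover,
\begin{itemize}
\item[(1)] if $\mu(c)>1$, then $\alpha(c)$ has period $pq$, $x=\beta(c)$, and $\lambda(c)\to1$ as $c\to c_0$;
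\item[(2)] if $\mu(c)<1$, then $\alpha(c)=v(c)$, and $x$ has exact period $q$ under $g_c^p$.
\end{itemize}
\end{lem}

\begin{proof}
There is one critical point, so $v_0$ has exactly $q$ attracting petals. Remove the non-resonant terms of $g_c^p$ up to order $q$ and rescale. This gives a local coordinate $u$ centered at $v(c)$, holomorphic in $c$, in which $G=g_c^{pq}$ reads
$$G(u)=u\big(\mu+u^q+O(u^{q+1})\big).$$
Fix a small $r>0$ depending on $\delta$. Call the components of $\{0<|u|<r,\ |\arg(-u^q)|<\pi/4\}$ attracting sectors, and those of $\{0<|u|<r,\ |\arg u^q|<\pi/4\}$ repelling sectors.

For real $\mu$ close enough to $1$, the map $G$ sends each attracting sector into itself. Indeed, write $-u^q=se^{i\theta}$. Then $G$ changes $\theta$ by $-(qs/\mu)(\sin\theta+O(r))$, which preserves the condition $|\theta|<\pi/4$. Also $|G(u)|\le|u|(\mu-s/2)$, which is less than $r$ when $\mu-1<(r/2)^q/2$. The local inverse is $G^{-1}(u)=u(\mu^{-1}-\mu^{-q-2}u^q+O(u^{q+1}))$. For the same reason, it sends each repelling sector into itself.

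At $c_0$, some iterate $G^n(0)$ of the critical point lies in an attracting sector $S^-$. The ray of angle $t$ is fixed by $G$ and lands along a repelling direction. So one of its closed fundamental segments lies in a repelling sector $S^+$. Both conditions persist for $c$ near $c_0$. For real $\mu$, it follows that $c\in\mc M$ and that the rest of the ray stays in $S^+$. This gives the estimate for $W$, since $r$ is small and $v_0\ne0$. The landing point $x$ is a fixed point of $G$ in $\ol{S^+}$.

Besides $u=0$, the map $G$ has $q$ fixed points in $\{|u|\le r\}$, and $g_c^p$ permutes them cyclically. They satisfy $u^q=(1-\mu)(1+o(1))$ and have multiplier $1+q(1-\mu)(1+o(1))$.

If $\mu>1$, these points are attracting and one of them lies in $S^-$. It attracts $S^-$, and hence the critical point, under $G$. So it is $\alpha(c)$, and $S^-\subset B_c$. The only fixed point in $\ol{S^+}$ is $u=0$. Thus $x=v(c)=\beta(c)$, and a segment in $S^-$ gives the path.

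If $\mu<1$, then $v(c)$ is attracting and attracts $S^-$. So $v(c)=\alpha(c)$, and $x$ is the repelling fixed point in $S^+$. By the Schwarz lemma, $G^{-n}\to x$ on $S^+$. Take $u_0\in S^+$ so small that the segments $[0,u_0]$ and $[u_0,G^{-1}(u_0)]$ lie in $B_c$. The first segment, followed by the images of the second under $G^{-n}$, $n\ge0$, gives the path.
\end{proof}

\begin{lem}\label{lem:gain}
Let $(c_0,v_0)$ be a satellite pair, and let the ray of angle $t_0$ land at $v_0$. Then arbitrarily near $(c_0,v_0)$ there is a satellite pair $(c_1,v_1)$, with a ray of angle $t_1$ landing at $v_1$, such that $W(c_1,t_1)<W(c_0,t_0)-2$.
\end{lem}

\begin{proof}
Let $\delta<1/10$ be so small that $\arg z$ varies by less than $1/10$ on $D(v_0,\delta)$, and that the following holds.
\begin{itemize}
\item[($*$)] Let $\phi$ be continuous on $\ol\D$ and holomorphic in $\D$, with $|\phi|\le2$ and $\phi(0)=0$. Then every path which $\phi$ maps into $D(v_0,\delta)$ has diameter less than $1/4$.
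\end{itemize}
This is possible because a path of diameter at least $1/4$ has harmonic measure at least an absolute constant $\kappa_0>0$ when seen from $0$. For such a path, the two-constants theorem would give $|v_0|\le\delta^{\kappa_0}4^{1-\kappa_0}$.

\vskip 0.24cm
\noindent{\bf The new pair}. Take an arc of parameters ending at $c_0$ on which $\mu>1$. By Lemma \ref{lem:local}, its final part lies in a hyperbolic component $H$, of period $P$ say, and $\lambda(c_0)=1$. The function $\alpha$ extends continuously to $\ol H$, since its cluster sets are connected and finite. We have $\alpha(c_0)=v_0$. Choose $\eta<1$ such that $|c-c_0|<\delta$ and $|\alpha(c)-v_0|<\delta/2$ on
$$N=\{c\in\ol H:|\lambda(c)-1|<\eta\}.$$
Choose $c_1\in N$ with $\lambda(c_1)=e^{2\pi i/q}$ for some $q\ge3$, and put $v_1=\alpha(c_1)$. Since $\lambda(c_1)\ne1$, the point $\alpha(c)$ is the unique continuation of $v_1$, so $v_1$ has exact period $P$. One point $v'$ of its cycle attracts $0$ under $g_{c_1}^P$. Apply Lemma \ref{lem:local}(2) to $(c_1,v')$ along the internal ray $\arg\lambda=2\pi/q$. It shows that $v'=v_1$. Thus $(c_1,v_1)$ is a satellite pair of type $(P,q)$.

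\vskip 0.24cm
\noindent{\bf The disc model}. For $c\in H$, let $\phi_c:\ol\D\to\ol{B_c}$ be the Riemann map with $\phi_c(0)=0$ and $\phi_c(1)=\beta(c)$. It is odd, and by Rad\'o's theorem it is continuous in $(c,z)\in H\times\ol\D$. Put $a=a(c)=\phi_c^{-1}(\alpha(c))$. Let $M_a$ be the automorphism of $\D$ with $M_a(a)=0$ and $M_a(1)=1$. The map $\phi_c^{-1}\circ g_c^P\circ\phi_c$ is an even Blaschke product of degree two fixing $a$ and $1$. So it equals $M_a^{-1}(M_{a^2}(z^2))$. Differentiating at $a$, we get
$$\lambda=\frac{2a}{1+|a|^2}\cdot\frac{1+\bar a}{1+a},\qquad \im\lambda=\frac{2(1-|a|^2)\im a}{(1+|a|^2)|1+a|^2}.$$
Hence $a\notin(-1,0]$ on $N\cap H$, and $\im a>0$ when $\im\lambda>0$. Moreover $a\to-1$ as $c\to c_1$, because $|a|\to1$ and any other limit point would force $\lambda\to1$.

By Lemma \ref{lem:local}(1), the ray of angle $t_0$ lands at $\beta(c)$ for some, hence all, $c\in H$. Let $\omega(c,z)$ be the continuous argument of $\phi_c(z)/z$ on $H\times\ol\D$ with
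$$\omega(c,1)=W(c,t_0)+2\pi t_0 .$$
Suppose that the ray of angle $t\in(t_0,t_0+1)$ lands at $\phi_c(e^{i\theta})$, where $0<\theta<2\pi$. The two rays and the arc $\phi_c(e^{i[0,\theta]})$ bound a simply connected region disjoint from $B_c$, which near $\infty$ consists of the rays with angles in $(t_0,t)$. This region omits $0$. Following $\arg z$ around its boundary gives
\begin{equation}\label{eq:arg}
\omega(c,e^{i\theta})+\theta=W(c,t)+2\pi t .
\end{equation}
The ray of angle $t_0+1/2$ lands at $\phi_c(-1)$. So $t>t_0+1/2$ if $\theta>\pi$.

\vskip 0.24cm
\noindent{\bf The gain}. On the connected set $N\cap H$, define $\Lambda(c)=\omega(c,a(c))+\operatorname{Arg}a(c)$, using the principal argument. This is a continuous argument of $\alpha(c)\in D(v_0,\delta)$. So it varies by less than $1/10$.

Take $c'\in N\cap H$ on the arc where $\mu>1$, so close to $c_0$ that Lemma \ref{lem:local} holds for $t_0$ and $\delta$. By ($*$), the path from $\alpha(c')$ to $\beta(c')$ pulls back under $\phi_{c'}$ into $D(1,1/4)$. Therefore
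\begin{equation}\label{eq:first}
|\Lambda(c')-\omega(c',1)|<1/10 .
\end{equation}

Take $c''\in N\cap H$ with $\arg\lambda(c'')=2\pi/q$. Choose it so close to $c_1$ that $|a(c'')+1|<1/4$ and that Lemma \ref{lem:local} holds, with $\delta/2$, for all rays landing at $v_1$. For the parameter $c''$, the landing points of these rays include a cycle of $g_{c''}^P$ of length $q$ on $\pa B_{c''}$. The Blaschke product maps the angles in $(0,\pi)$ increasingly onto $(0,2\pi)$, and it maps $\pm1$ to $1$. So the cycle contains a point $\phi_{c''}(e^{i\theta})$ with $\pi<\theta<2\pi$. Let $t_1\in(t_0+1/2,t_0+1)$ be the angle of one of these rays landing there. By ($*$), the path from $\alpha(c'')$ to this point pulls back into $D(-1,1/2)$. It starts at $a(c'')$, which lies in the upper half-plane. Along it, $\operatorname{Arg}a(c'')$ therefore continues to $\theta$, and
\begin{equation}\label{eq:second}
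|\Lambda(c'')-\omega(c'',e^{i\theta})-\theta|<1/10 .
\end{equation}
Now \eqref{eq:arg}--\eqref{eq:second} give
$$W(c'',t_1)<W(c',t_0)-2\pi(t_1-t_0)+\tfrac3{10}<W(c',t_0)-\pi+\tfrac3{10}.$$
Passing from $c'$ and $c''$ to $c_0$ and $c_1$ costs less than $2\delta<1/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spiral}]
The set $\{(c,v):c\in\mc M,\ v\in K_c\}$ is compact. Start with $(c_0,v_0,t_0)=(-3/4,-1/2,1/3)$. Given $(c_n,v_n,t_n)$, Lemma \ref{lem:slide} provides $\zeta_n$ with $\Theta_{c_n,v_n}(\zeta_n)<W(c_n,t_n)+1$. Choose a compact neighborhood $V_n$ of $(c_n,v_n)$ in this set, contained in $V_{n-1}$ if $n\ge1$, on which $v\ne0$ and $\Theta_{c,v}(\zeta_n)<W(c_n,t_n)+1$. Choose the next pair in the interior of $V_n$ by Lemma \ref{lem:gain}. For $(c,v)\in\bigcap V_n$ we have $\Theta_{c,v}(\zeta_n)\to-\infty$.
\end{proof}

\section{Construction of the rational maps}
Fix $(c,v)$ as in Theorem \ref{thm:spiral}, and write $g$, $K$, $\psi$, $\Theta$ for the corresponding objects. Suppose that all critical values of a rational map $Q$ lie in $K$. Then for each pole $p$ there is a univalent inverse branch $\xi_p$ of $Q$ on $\omC\sm K$ with $\xi_p(\infty)=p$. The images of these branches are disjoint.

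\begin{lem}\label{lem:Q}
In each of the degrees $2$ and $3$ there is a rational map $Q$ with all critical values in $K$, with $Q(0)=\infty$ and $Q(w)\sim w$ at $\infty$, such that
\begin{itemize}
\item[(1)] $\arg(\xi_\infty(\psi(\zeta))/\zeta)$ is unbounded on $\omC\sm\ol\D$;
\item[(2)] if $\deg Q=3$ and $p$ is the third pole, then $\arg\xi_p(\psi(\zeta))$ is unbounded on $\omC\sm\ol\D$.
\end{itemize}
\end{lem}

\begin{proof}
In degree $2$ take $Q_2(w)=w+v^2/(4w)$. Its inverse branches are $w_v$ and $\hat w=v^2/(4w_v)$.

For degree $3$, take two periodic rays which land at distinct points $y_1,y_2\ne\pm v$. They cut $\psi(\{1<|\zeta|<2\})$ into two open sectors. On one of them, say $N$, the function $\Theta\circ\psi^{-1}$ is unbounded. So $\arg\hat w$ is unbounded on $N$. Let $I$ be the crosscut of $\omC\sm K$ from $y_1$ to $y_2$ which cuts off $N$. It lifts by $\hat w$ to an arc $\hat I$, which avoids $0$ and the image of $w_v$.

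Slit the source sphere of $Q_2$ along $\hat I$, slit a copy of the target sphere along $I$, and glue the two slits crosswise. The result is a sphere. On it, $Q_2$ and the identity define a branched covering $Q$ of degree $3$ with critical values $\pm v,y_1,y_2$. Pull back the complex structure. Uniformize so that the inclusion $\iota$ of $\omC\sm\hat I$ fixes $0$ and $\infty$ and is tangent to the identity at $\infty$. The function $\iota(w)/w$ extends continuously, without zeros, to the closed disc obtained by cutting $\omC$ along $\hat I$. So its argument is bounded. Now (1) holds because $\xi_\infty=\iota\circ w_v$. The branch $\xi_p$ starts on the second sheet and passes to the first across $I$. So $\xi_p=\iota\circ\hat w$ on $N$, which gives (2).
\end{proof}

Fix such a map $Q$, and let $\kappa\ne0$ be its residue at $0$. We modify $R(Z)=1-Z^{-2}$ near its superattracting cycle $1\mapsto0\mapsto\infty\mapsto1$. Let $S>0$ be large. All asymptotic notation below refers to $S\to\infty$. Choose $\epsilon$ with $-2\epsilon^3=\kappa S^{-18}$, so that $|\epsilon|\asymp S^{-6}$. Introduce three M\"obius coordinates by
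$$Z=1-\epsilon^4z_0=\epsilon z_1=-1/(\epsilon^2z_2).$$
Near the cycle, $R$ maps the point $z_j=z$ to the point
$$z_1=\kappa S^{-18}z\,(1+O(S^{-24}z)),\qquad z_2=z^2/(1-\epsilon^2z^2),\qquad z_0=z^2,$$
for $j=0,1,2$ respectively. The discs $\{|z_0|<2S^{21}\}$, $\{|z_1|<2S^3\}$ and $\{|z_2|<2S^6\}$ are disjoint. Let $\Phi=R$ outside them. Inside them, define $\Phi$ by the following table, where $m(z)=(z^{-1}+S^{-5}+S^{-18}z)^{-1}$.
$$
\begin{array}{l|l|l}
\text{point}&\text{region}&\text{image under }\Phi\\ \hline
z_0=z&|z|\le S^3&z_1=z\\
z_0=z&2S^3\le|z|\le S^{15}&z_1=m(z)\\
z_0=z&2S^{15}\le|z|\le S^{21}&z_1=Q(S^{18}/z)\\
z_1=z&|z|\le S^3&z_2=g(z)\\
z_2=z&|z|\le S^6&z_0=g(z)
\end{array}
$$
Five transition annuli $\{r\le|z|\le2r\}$ remain, one just outside each region. On $\{r/2<|z|<4r\}$, both adjacent formulas equal the same monomial times $1+o(1)$. In order, the monomials are $z$, $S^{18}/z$, $\kappa S^{-18}z$, $z^2$ and $z^2$. Interpolate between the two formulas with a fixed smooth cut-off function of $|z|/r$. By Cauchy's estimates, the result is an orientation-preserving local diffeomorphism on the transition annulus. Thus $\Phi$ is quasiregular.

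The preimages of $Z=\infty$ come from the two zeros of $g$ in the fourth row, the two poles of $m$ (near $-S^5$ and $-S^{13}$), and the poles of $Q$ other than $0$ and $\infty$. Hence $\deg\Phi=\deg Q+2$.

Let $\Omega=\{S^6<|z_0|<S^{12.5}\}$. Up to factors $1+o(1)$, the first six images of any point of $\Omega$ are
\begin{equation}\label{eq:trap}
z_1=S^5,\quad z_2=S^{10},\quad z_0=S^{20},\quad z_1=\kappa S^2,\quad z_2=\kappa^2S^4,\quad z_0=\kappa^4S^8 .
\end{equation}
The last one lies in $\Omega$. So $\mc O=\bigcup_{n\ge1}\Phi^n(\Omega)$ is a forward invariant open set which avoids the transition annuli. The transition annuli lie along the chain
\begin{equation}\label{eq:chain}
|z_0|\asymp S^3,\,S^{15}\text{ or }S^{21}\ \longmapsto\ |z_1|\asymp S^3\ \longmapsto\ |z_2|\asymp S^6\ \longmapsto\ |z_0|\asymp S^{12},
\end{equation}
which ends in $\Omega$.

\vskip 0.24cm
\noindent{\bf Raising the degree}. Let $z_*\in\Omega$ be the point $z_0=S^{10}$. It is not critical, since the critical points of $m$ are $\pm S^9$. Let $k\ge1$ and $y\ne\Phi(z_*)$. Choose a M\"obius coordinate $U$ with $U(\Phi(z_*))=0$ and $U(y)=\infty$. Use $u=U\circ\Phi$ as a coordinate on a small disc $\Delta=\{|u|<2r\}$ about $z_*$, where $\{|U|\le3r\}\subset\mc O$. On $\Delta$, replace $\Phi$ by
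\begin{equation}\label{eq:pole}
U=u+\eta\,\chi(u)\,u^{-k}.
\end{equation}
Here $\chi$ is smooth with compact support in $\Delta$, $\chi=1$ on $\{|u|\le r\}$, and $\eta>0$ is small. The new map is quasiregular, and its degree is larger by $k$. The new transition annulus $\{r\le|u|\le2r\}$ is mapped into $\mc O$. So are the new critical points, except possibly $z_*$, which is mapped to $y$. The disc $\Delta$ avoids the sets in \eqref{eq:trap} and \eqref{eq:chain}.

\vskip 0.24cm
From now on, $\Phi$ denotes the map with or without this modification. Every orbit visits the transition annuli at most three times. So the iterates of $\Phi$ are uniformly quasiregular, and $\Phi$ is quasiconformally conjugate to a rational map $f$ \cite{Sh}. We identify the two spheres by the conjugacy and keep the coordinates $z_j$. Then $\mc O$ and $\Omega\sm\Delta$ lie in $F_f$.

The three copies of $K$, one in each coordinate, are permuted by $f$, and $f^3=g^2$ near them. Their interiors lie in $F_f$. Their boundaries lie in $J_f$, since topologically repelling periodic points are dense there. So these boundaries lie in periodic Julia components. Apart from $y$, every critical value of $f$ lies in $\mc O$ or in a copy of $K$. Therefore
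\begin{equation}\label{eq:crit}
\text{no critical value other than $y$ lies in a wandering Julia component.}
\end{equation}

\begin{lem}\label{lem:example}
The map $F=f^3$ has an annular system with one vertex which satisfies the hypotheses of Theorem \ref{thm:system}{\rm(2)}, and those of Theorem \ref{thm:system}{\rm(3)} if $\deg Q=3$. Its annuli and coverings are not affected by the modification \eqref{eq:pole}.
\end{lem}

\begin{proof}
Let $D=\{|z_0|<S^{19.6}\}$ and $A=D\sm K$. The map $f$ sends $D_2=\{|z_2|<S^{9.8}\}$ onto $D$ with degree two. It sends a disc $D_1$, bounded by a curve $|z_1|=S^{4.9}(1+o(1))$, onto $D_2$ with degree two. For both maps, the preimage of $K$ is $K$ and contains the critical point. So $f^2:D_1\sm K\to A$ is a covering of degree $4$.

Consider two maps from $\{|z|\le2S^{4.9}\}$ to the $z_1$-plane. The map $e_0$ sends $z$ to the $\Phi$-image of the point $z_0=z$. For $z\notin K$, the map $e_1$ sends $z$ to the $\Phi$-image of the point $z_0=S^{18}/\xi_\infty(z)$, and on $K$ it is the identity. Since $\xi_\infty$ is bounded away from $0$, both maps are the identity on $\{|z|\le S^2\}$. Since $m(S^{18}/w)=m(w)$, both equal $z(1+o(1))$ on the rest of the disc. By the argument principle, each $e_j$ maps $e_j^{-1}(D_1)$ homeomorphically onto $D_1$. In the coordinate $z_0$, set
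$$A_0=e_0^{-1}(D_1\sm K),\qquad A_1=\frac{S^{18}}{\xi_\infty(e_1^{-1}(D_1\sm K))},\qquad A_2=\frac{S^{18}}{\xi_p(D_1\sm K)},$$
where $A_2$ is present only if $\deg Q=3$. Each of these annuli is mapped homeomorphically onto $D_1\sm K$ by $f$. So $F:A_j\to A$ is a covering of degree $4$. We have $A_0\subset\{|z_0|<S^5\}$, while $A_1$ and $A_2$ are disjoint subsets of $\{S^{13}<|z_0|<S^{19}\}$. None of these sets, nor $D_1$ or $D_2$, meets $\Delta$. The letters $0$ and $1$ are essential, with $\sigma_0=1$ and $\sigma_1=-1$. The letter $2$ is inessential, since $A_2$ lies in the disc $S^{18}/\xi_p(\omC\sm K)\subset A$.

On $F(\pa D)$ we have $|z_0|\asymp S^{6.4}$, so $\pa D\subset F_f$. The successive preimages of the circle $|z_0|=S^8$ under $F|_{A_0}$ are Jordan curves in $F_f$ which surround $K$ and shrink to it. Hence a Julia component which meets $A$ lies in $A$, and we have an annular system. Take $b=1$, and let $\Sigma$ contain the images of $h_1$ and $h_2$. The words $10$ and $11$ belong to $\mc L$, and the words $20^n$ are inessential blocks. Here $0^n$ denotes $n$ letters $0$.

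It remains to estimate the winding. We may assume that $\rho|_\R$ runs counterclockwise. Let $\gamma:\R\to\wt A$ be a lift of the curve $z_0=\psi(e^{1+2\pi it})$. Then $\dist(\gamma(t),t)$ is bounded. Let $(u,\xi)$ be $(10^n,\xi_\infty)$ or $(20^n,\xi_p)$. All the preimages involved lie where the maps are given exactly by $g$ and $Q$. So $\rho_u(\gamma(4^{n+1}x))$ is the point
$$z_0=S^{18}/\xi(\psi(\zeta)),\qquad \zeta=\exp\big(4^{-n-1}+2\pi i(x+x_n)\big),$$
for some constant $x_n\in\R$. On $\Sigma$, the difference between $2\pi\re z$ and a continuous argument of $z_0(\rho(z))$ is periodic, hence bounded. With $S$ now fixed, \eqref{eq:coarse} gives
$$2\pi\re h_u(4^{n+1}x)=-\arg\xi(\psi(\zeta))+C_n+O(1),$$
uniformly in $n$ and $x$, where $C_n$ does not depend on $x$. Thus, up to $O(1)$, the number $2\pi\amp(10^n)$ is the oscillation of $\arg(\xi_\infty(\psi(\zeta))/\zeta)$ on the circle $|\zeta|=\exp(4^{-n-1})$. Likewise, the length of $2\pi\re h_{20^n}(\R)$ is the oscillation of $\arg\xi_p(\psi(\zeta))$ on this circle. Both functions are harmonic on $\omC\sm\ol\D$, and they are unbounded by Lemma \ref{lem:Q}. By the maximum principle, both oscillations tend to $\infty$.
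\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\deg Q=2$ if $d=4$, and $\deg Q=3$ if $d\ge5$. If $d>5$, apply \eqref{eq:pole} with $k=d-5$ and $y\in\mc O$. By \eqref{eq:crit}, the wandering Julia components contain no critical values, and hence no critical points. Lemma \ref{lem:example} and Theorem \ref{thm:system} give the pseudo-circles and pseudo-arcs $X$. They wander under $f$ because they wander under $f^3$. It remains to consider their images.

A pseudo-arc has connected complement, and this property passes from a Julia component to its images \cite[\S2]{CPY}. These images contain no critical values. So every $f^j$ is injective on $X$.

Let $X=\bigcap T_n$ be one of the pseudo-circles. For large $n$, the map $f^j\circ\rho_{w_n}$ is again a universal covering of an annulus, whose deck transformations are integer translations. The proof of Lemma \ref{lem:thin}(1), applied to the annuli $f^j(T_n)$, shows that $f^j(X)$ is circle-like and separating. Given two intersecting subcontinua of $f^j(X)$, take the components of their preimages through a common point of $X$. These lie in $X$, so they are nested, and they map onto the given subcontinua. Thus $f^j(X)$ is hereditarily indecomposable.
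\end{proof}

For the last proof we need composants. The {\bf composant} of a point of a continuum $X$ is the union of the proper subcontinua containing it. A pseudo-circle has uncountably many composants, which are dense and pairwise disjoint \cite{Na}. A composant of $X\subset\omC$ is {\bf external} if some continuum in $\omC$ meets both this composant and $\omC\sm X$, but does not meet every composant.

\begin{thmK}[\cite{Kr}]
The union of the external composants of an indecomposable plane continuum $X$ is of first category in $X$.
\end{thmK}

\begin{lem}\label{lem:root}
Let $X\subset\D$ be a pseudo-circle which is the common boundary of its two complementary components. Suppose that $0\in X$ and that the composant $C$ of $0$ is not external. Let $P(z)=z^k$ and $Y=P^{-1}(X)$. Then $Y$ is a continuum, and no proper subcontinuum of $Y$ is mapped onto $X$.
\end{lem}

\begin{proof}
Every component of $Y$ maps onto $X$, hence contains $0$. So $Y$ is connected. Let $Y_0$ be a minimal subcontinuum of $Y$ with $P(Y_0)=X$. We must show that $Y_0=Y$.

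Let $z\in Y_0$ with $P(z)\notin C$, and let $T\ni P(z)$ be a proper subcontinuum of $X$. Then $T$ omits $0$ and does not separate $\omC$. So $P^{-1}(T)$ consists of $k$ homeomorphic lifts. We claim that the lift through $z$ lies in $Y_0$. Take a continuous increasing family of continua from $\{z\}$ to $Y_0$ \cite{Na}. Their images grow continuously from a point to $X$, and each of them is nested with $T$. So one of them equals $T$, which proves the claim.

The union of these lifts over all $T$ is connected and maps onto a composant. By minimality, its closure is $Y_0$. Hence two rotations of $Y_0$ by $k$-th roots of unity either coincide or are disjoint over $X\sm C$. Let $j$ be the order of the group of these rotations which preserve $Y_0$. If $j=k$, then $Y_0=Y$.

Suppose that $j<k$. The points of $Y_0$ over $x\in X\sm C$ have a common $j$-th power $\varrho(x)$. Since $Y_0$ is compact, $\varrho$ is continuous, and $\varrho(x)^{k/j}=x$. Each $x\in X\sm C$ is the center of a disc in which $\varrho$ agrees with a holomorphic branch of this root. These branches agree on the overlaps of the discs with half the radii. So the root extends to an open set $V\subset\C\sm\{0\}$ containing $X\sm C$. No Jordan curve in $V$ can surround $0$. Hence $0$ and $\infty$ lie in the same component of $\omC\sm V$. This continuum meets $X$ only in $C$, so $C$ is external, contrary to the hypothesis.
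\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wada}]
Take $\deg Q=2$, and let $X=\bigcap A_{w_n}$ be a pseudo-circle given by Theorem \ref{thm:system}(2) for the unmodified map. By Krasinkiewicz's Theorem, choose $y\in X$ in a composant which is not external. Apply \eqref{eq:pole} with this $y$ and $k=n-1$. The new map $f$ has degree $n+3$. By Lemmas \ref{lem:example} and \ref{lem:thin}, $X$ is still a wandering Julia component. It lies in the disc $D'=\{|U|>r\}$.

For small $\eta$, the component of $f^{-1}(D')$ containing $z_*$ lies in $\{|u|<r/2\}$. It is mapped onto $D'$ with degree $k$, branched only at $z_*$. In suitable disc coordinates this map is $z\mapsto z^k$, with $y=0$. Let $Y$ be the preimage of $X$ in this disc. It is a component of $f^{-1}(X)$, hence a wandering Julia component.

The complementary component of $X$ contained in $D'$ has $k$ preimages in this disc. The other one gives a single component of $\omC\sm Y$. So $\omC\sm Y$ has exactly $k+1=n$ components. The boundary of each is a subcontinuum of $Y$ which maps onto $X$. By Lemma \ref{lem:root}, it equals $Y$.
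\end{proof}

\end{document}
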